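# Negative edge correlation for random forests in $\mathbb Z^d$: convergent expansion, RG and lowest order dominance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edges of a random forest are conjectured to be negatively correlated. For the arboreal gas, which has weight $\beta$ per edge, the limit $\beta=\infty$ is the uniform spanning tree, and a fixed finite graph can be studied by expanding in $1/\beta$. On a lattice this is not enough. The spanning tree correlation vanishes for infinitely many pairs of edges, and the expansion must be controlled uniformly in the volume and in the distance, in a massless phase. We prove that for every $d\ge3$ and all sufficiently large $\beta$, any two distinct edges of $\mathbb Z^d$ are strictly negatively correlated. Minus their covariance is comparable to $Y^2+\beta^{-1}\ell^{-2d}$, where $Y$ is the transfer current and $\ell$ the distance. The proof uses a convergent fermionic expansion and Renormalization Group (RG) methods. Extra subtractions, justified by reflections and by a supersymmetric Ward identity, show that every order decays as fast as the lowest ones, which therefore decide the sign.

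## 1. Introduction and main results

### 1.1 Negative correlation for random forests

A *forest* of a finite graph is a set $F$ of edges without cycles. We write $k(F)$ for the number of its trees, isolated vertices included. The *arboreal gas* gives $F$ a probability proportional to $\beta^{|F|}$. The negative correlation conjecture states that, for distinct edges $e,f$,

$$\operatorname{Cov}(e,f):=\mathbb P_\beta(e,f\in F)-\mathbb P_\beta(e\in F)\,\mathbb P_\beta(f\in F)\le0 .\tag{1}$$

For $\beta=1$ it goes back to Kahn [2] and Winkler (see [3]). Grimmett and Winkler [4] checked it on graphs with at most eight vertices. The form with general $\beta$ is stated in [5]. The arboreal gas is a $q\to0$ limit of the random cluster model, and (1) is the simplest candidate for a substitute of the FKG inequality there.

At $\beta=\infty$ one obtains the uniform spanning tree. There $\operatorname{Cov}(e,f)=-Y^2$, where $Y$ is the current through $f$ when a unit current is driven between the endpoints of $e$ [7]. For finite $\beta$, Brändén and Huh [8] proved the weaker inequality $\mathbb P_\beta(e,f\in F)\le2\,\mathbb P_\beta(e\in F)\mathbb P_\beta(f\in F)$. The conjecture is known for series–parallel graphs [9] and, at $\beta=1$, for complete and complete bipartite graphs [10–12]. Related results for the random cluster model are in [13]. Adjacent edges were treated by Huang [14] for large $\beta$, and recently in [15] for $\beta=1$.

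The closest work is that of Çiçeksiz and Ravichandran [16], who consider an arbitrary finite graph at sufficiently large $\beta$. A threshold on $\beta$ valid for all graphs would give the whole conjecture. Indeed, a path of $n$ edges acts as one edge of weight $\beta^n/((1+\beta)^n-\beta^n)$, and parallel weights add, so any weight can be approximated.

To our knowledge, (1) was not known for all pairs of edges of $\mathbb Z^d$, $d\geq2$, at any $0<\beta<\infty$. For $d\ge3$ and large $\beta$, Bauerschmidt, Crawford and Helmuth [6] proved that the model percolates and has massless correlations. This makes perturbation around the spanning tree delicate. The leading term $-Y^2$ is at most of order $\ell^{-2d}$ at distance $\ell$, and it can vanish. Power counting bounds the corrections only by $\ell^{-2(d-2)}$. We close this gap and prove (1) in that phase.

### 1.2 The model and the main results

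Let $d\ge3$, $L\geq3$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. We use the following notation.

- $|x|$ is the maximum norm, minimized over representatives on $\Lambda$. The unit vectors are $\mathbf e_1,\dots,\mathbf e_d$.
- An edge $g=\{x,x+\mathbf e_m\}$ has base point $x$. We put $\nabla_gu=u(x+\mathbf e_m)-u(x)$, and $\bar u_g$ is the average of $u$ over the two endpoints. The vector $b_g$ is defined by $\langle b_g,u\rangle=\nabla_gu$.
- $H=\sum_gb_gb_g^{\mathsf T}$ is the graph Laplacian. $G_\Lambda$ inverts it on functions of mean zero and vanishes on constants. $G$ is the Green function of $\mathbb Z^d$.
- Given edges $e\ne f$, let $\ell$ be one plus the distance between their base points. Let $H\varphi=b_e$ and $H\chi=b_f$. The transfer current is $Y=\nabla_f\varphi=\nabla_e\chi$.

Constants $c,C>0$ depend only on $d$ and may change from line to line.

**Theorem 1.** *Let $d\ge3$. There is $\beta_0=\beta_0(d)$ such that the following holds for all $\beta\ge\beta_0$.*

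*(i) For every $L$, any two distinct edges of $\Lambda$ with $\ell\le cL$ satisfy*

$$\frac12Y^2+\frac{c}{\beta\,\ell^{2d}}\;\le\;-\operatorname{Cov}(e,f)\;\le\;Y^2+\frac{C}{\beta\,\ell^{2d}} .\tag{2}$$

*The remaining pairs satisfy $\operatorname{Cov}(e,f)\le C\beta^{-2}L^{-2d}$.*

*(ii) In every weak limit of these measures as $L\to\infty$, (2) holds for all pairs of distinct edges of $\mathbb Z^d$, with $Y$ the transfer current of $\mathbb Z^d$. In particular, all pairs are strictly negatively correlated.*

The term of order $1/\beta$ in (2) is essential. Take two edges in direction $m$ whose base points differ by $x=(n,\dots,n)\neq0$. Then $Y=2G(x)-G(x+\mathbf e_m)-G(x-\mathbf e_m)$ does not depend on $m$, and its sum over $m$ is $HG(x)=0$. These edges are independent at $\beta=\infty$. At large finite $\beta$ their covariance is of order $-\beta^{-1}|n|^{-2d}$.

Put $\varepsilon=1/\beta$ and, for edge weights $w=(w_g)$,

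$$\mathcal Z(\varepsilon,w)=\sum_F\varepsilon^{k(F)-1}\prod_{g\in F}w_g .$$

Then $\operatorname{Cov}(e,f)=\partial_{w_e}\partial_{w_f}\log\mathcal Z$ at $w\equiv1$. This is a rational function of $\varepsilon$. The main estimate of the paper concerns its complex values.

**Theorem 2.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ such that, for every $L$ and every complex $|\varepsilon|\le\varepsilon_0$, one has $\mathcal Z(\varepsilon,1)\neq0$ and*

$$|\operatorname{Cov}(e,f)|\le C\ell^{-2d}\qquad\text{for all }e\ne f .\tag{3}$$

### 1.3 Sketch of the proof

The strategy comes from the work of Mastropietro and Bianchessi [1] on the anomalous gyromagnetic factor. There the expansion converges, but its dimensional bound lacks a small factor that is present at lowest order. They subtract more local terms than convergence requires, and use exact and approximate symmetries to show that the additional terms vanish. The small factor then appears at every order, and the lowest order dominates.

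Here the small factor is $\ell^{-2d}$. The arboreal gas is a quartic fermionic theory [17], and an edge is a local observable. Under the RG this observable could generate $\bar\psi\psi$ and $\bar\psi\nabla\psi$, of dimensions $d-2$ and $d-1$. Both are harmless for convergence, but either would destroy (3). We subtract them. The second vanishes by reflection about the midpoint of the edge. The first is forbidden by a supersymmetry which the multiscale decomposition breaks, so it is nonzero on intermediate scales. A Ward identity on the last scale shows that its total is $O(L^{-2})$. Running its flow backwards from there gives the observable dimension $d$, and (3) follows.

By Cauchy's estimate, it remains to compute two Taylor coefficients in $\varepsilon$. The first is $-Y^2$. Up to terms proportional to $Y$, the second is minus a sum of squares of size at least $c\ell^{-2d}$.

Other ingredients are also borrowed. The irrelevance of the quartic term by anticommutativity, and the use of a Ward identity to place the model on the critical trajectory, are from [6]. Our norms are variants of those in [18], and we Wick order the effective potentials as in [19]. The formula for two-tree forests in Section 4 is due to Liu and Chow [21]; see [22] for its form in terms of resistances. We claim no novelty for the sign of the first correction on a fixed graph, for which see [14, 16].

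### 1.4 Open problems and remarks

We do not prove the conjecture for general graphs, for $d=2$, or for $\beta<\beta_0$. We have not tried to estimate $\beta_0$. On a finite torus, the sign remains undetermined for pairs at distance larger than $cL$. The Hessian of the torus Green function can degenerate there, and one more order in $\varepsilon$ seems necessary.

Section 2 sets up the RG. Section 3 controls its flow and proves Theorem 2. Section 4 evaluates the lowest orders and proves Theorem 1.

## 2. Renormalization Group analysis

By symmetry we take $e=\{0,\mathbf e_1\}$ and $f=\{b,b+\mathbf e_k\}$, with $b\in\mathbb Z^d$ a representative of minimal norm. Thus $\ell=1+|b|$.

### 2.1 Grassmann representation and Ward identity

Attach Grassmann variables $\bar\psi_x,\psi_x$ to the vertices. Put $n_x=\bar\psi_x\psi_x$ and normalize the integral by $\int\prod_xn_x=1$. For $g=\{u,v\}$ and $\kappa\in\mathbb C$ let

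$$O_g=\nabla_g\bar\psi\,\nabla_g\psi-\kappa\,n_un_v .$$

We use the identity of [17], valid on any finite graph:

$$\int\exp\Big(\sum_gw_gO_g+\sum_x\nu_xn_x\Big)=\sum_F\prod_{g\in F}w_g\prod_{T\text{ tree of }F}\Big(\kappa+\sum_{x\in T}(\nu_x-\kappa)\Big).\tag{4}$$

Take $\nu_x\equiv\nu$. Call $S$ the exponent in (4) and $Z$ the integral, and put $\Psi=\sum_x\psi_x$, $\bar\Psi=\sum_x\bar\psi_x$.

**Lemma 1 (Ward identity).** *For all edge weights,*

$$(\nu-\kappa)\int\bar\Psi\Psi\,e^S=|\Lambda|Z-\kappa\,\partial_\nu Z .\tag{5}$$

*Proof.* The odd derivation $\mathsf T=\sum_x(1-\kappa n_x)\,\partial/\partial\bar\psi_x$ satisfies $\mathsf Tn_x=\psi_x$. Also

$$\mathsf T(\nabla_g\bar\psi\nabla_g\psi)=\kappa(n_u\psi_v+n_v\psi_u)=\kappa\,\mathsf T(n_un_v),$$

so $\mathsf TO_g=0$ and $\mathsf TS=\nu\Psi$. Integration by parts gives $\int\mathsf TF=\kappa\int\Psi F$ for every element $F$ of the Grassmann algebra. Apply this to $\bar\Psi e^S$. $\square$

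We choose $w_g=(1+y)(1+J_g)$ and $\kappa=\lambda/(1+y)$, where only $J_e$ and $J_f$ are nonzero. Here $\lambda$ is small, and $y,\nu$ will be fixed later. We compute modulo $J_e^2$ and $J_f^2$. With

$$\mathsf n=\sum_xn_x,\qquad\mathsf k=\sum_g\nabla_g\bar\psi\nabla_g\psi,\qquad\mathsf q=\sum_{g=\{u,v\}}n_un_v,$$

we have $S=\mathsf k+\mathcal V_0$, where

$$\mathcal V_0=\nu\mathsf n+y\mathsf k-\lambda\mathsf q+(1+y)(J_eO_e+J_fO_f).\tag{6}$$

The arboreal gas corresponds to $\nu=\kappa$. In that case (4) gives

$$Z=(1+y)^{|\Lambda|}\,\varepsilon\,\mathcal Z(\varepsilon,1+J),\qquad\varepsilon=\frac{\lambda}{(1+y)^2}.\tag{7}$$

### 2.2 Multiscale decomposition

Fix $N$ by $2^N\le L<2^{N+1}$. The symbol $\nabla^\alpha$ denotes iterated forward differences. A bar over a covariance denotes its periodization modulo $L$.

**Lemma 2 (propagator bounds).** *There are functions $\Gamma_0,\dots,\Gamma_N$ on $\mathbb Z^d$, invariant under the cubic group, and a constant $\gamma=\gamma(d)\geq1$, such that $\sum_j\bar\Gamma_j=G_\Lambda$ and*

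$$|\nabla^\alpha\Gamma_j(x)|\le C2^{-j(d-2+|\alpha|)}e^{-2|x|/2^j},\qquad|\alpha|\le6,\tag{8}$$

$$\sum_{i=j}^N\frac1{|\Lambda|}\sum_p|\hat\Gamma_i(p)|\,|p|^{2m}\le\gamma^22^{-j(d-2+2m)},\qquad m=0,1,2,3,\tag{9}$$

*where $p\in(2\pi/L)\mathbb Z^d\cap(-\pi,\pi]^d$. Moreover, for $|x|\le L/2$ and $|\alpha|\le2$,*

$$|\nabla^\alpha G_\Lambda(x)|\le C(1+|x|)^{2-d-|\alpha|},\qquad|\nabla^\alpha(G_\Lambda-G)(x)|\le CL^{2-d-|\alpha|}.\tag{10}$$

The proof is in Appendix A. For a covariance $\Gamma$ let

$$\Delta_\Gamma=\sum_{x,x'}\Gamma(x-x')\frac{\partial}{\partial\psi_{x'}}\frac{\partial}{\partial\bar\psi_x}.$$

Then $e^{\Delta_\Gamma}$ is the Gaussian convolution with covariance $\Gamma$. We write $\mathbb E_j$ and $\mathbb E_{\ge j}$ for the convolutions with $\bar\Gamma_j$ and $\sum_{i\ge j}\bar\Gamma_i$, with $\mathbb E_{\ge N+1}$ the identity. The effective potentials are defined by $e^{\mathcal V_{j+1}}=\mathbb E_je^{\mathcal V_j}$. We follow their Wick ordered versions $F_j=\mathbb E_{\ge j}\mathcal V_j$.

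### 2.3 Functionals and norms

We keep all kernels on $\mathbb Z^d$. A *field* $a$ is $\nabla^\alpha\bar\psi_x$ or $\nabla^\alpha\psi_x$, with $x\in\mathbb Z^d$ and $|\alpha|\le3$. Its size on scale $j$ is

$$s_j(a)=2^{-j(\frac{d-2}2+|\alpha|)} .$$

A *monomial* $M$ is a product of equally many fields of the two kinds. Let $D(M)$ be the diameter of the set formed by the points $x$ of its fields and by the *root* $0$.

A *local functional* is a series $A=\sum_Mc_MM$. Two series are identified if they agree after the differences are expanded and the coefficients antisymmetrized. Set

$$\|A\|_{j,r}=\inf\sum_M|c_M|\,e^{2^{-j}D(M)}\prod_{a\in M}r\,s_j(a),$$

where the infimum is over all representations of $A$. This is a quotient of a weighted $\ell^1$ norm, so it defines a Banach space. Functionals rooted at $b$ are measured in the same way, with $b$ in place of $0$.

A *bulk functional* is a sum $V=\sum_{x\in\mathbb Z^d}\tau_xv$ of translates of a local density $v$. Its norm is $\|V\|_{j,r}=2^{dj}\inf_v\|v\|_{j,r}$. All our bulk functionals are invariant under the cubic group, although their densities need not be.

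We write $A^\varnothing$ for the constant term of $A$, and $V^\varnothing$ for that of a density of $V$. Fix $\rho=10\gamma$. For both kinds of functionals we abbreviate

$$[A]_j=\|A\|_{j,\rho},\qquad\|A\|_j=\|A-A^\varnothing\|_{j,\sqrt2\rho}.$$

A local functional is *folded* onto $\Lambda$ by inserting periodic fields. A bulk functional is folded by doing so in $\sum_{x\in\Lambda}\tau_xv$. The operators $\mathbb E_j$ and $\mathbb E_{\ge j}$ act on functionals on $\mathbb Z^d$ through the periodic functions $\bar\Gamma_i$, and they commute with folding.

By (9), the covariance of two fields $a,a'$ under any of these operators is an inner product of vectors of norms at most $\gamma s_j(a)$ and $\gamma s_j(a')$. By Gram's inequality, the contraction of a set of fields is therefore bounded by $\prod_a\gamma s_j(a)$. Summing over the contracted subset gives

$$\|\mathbb E_{\ge i}^{\pm1}A\|_{j,r}\le\|A\|_{j,r+\gamma},\qquad i\ge j .\tag{11}$$

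Let $n_e=(n_0+n_{\mathbf e_1})/2$. Since $n_un_v=n_u\nabla_g\bar\psi\nabla_g\psi$ for $g=\{u,v\}$ and $d\geq3$, we have

$$\|n_e\|_j\le C2^{-(d-2)j},\qquad\|\mathsf n\|_j\le C4^j,\qquad\|\mathsf k\|_j\le C,\qquad\|\mathsf q\|_j\le C2^{-j}.\tag{12}$$

### 2.4 Localization

The quadratic part of a bulk functional $V$ has a Fourier symbol. By cubic symmetry it equals $\nu(V)+y(V)|p|_2^2+O(|p|^4)$. We define

$$\mathcal LV=\nu(V)\,\mathsf n+y(V)\,\mathsf k,\qquad\mathcal RV=V-\mathcal LV .$$

For a local functional we define $z(A)$ through its value on a constant field $\psi\equiv\theta$:

$$A(\theta)=A^\varnothing+z(A)\,\bar\theta\theta .$$

We call $A$ *symmetric* if it is invariant under the reflections $x_1\mapsto1-x_1$ and $x_m\mapsto-x_m$ for $m\geq2$. These preserve $e$.

**Lemma 3 (renormalized bounds).** *Let $h=j+m$ with $m\ge1$.*

*(a) For $A$ local and $V$ bulk,*

$$\|A\|_h\le C2^{-(d-2)m}[A]_j,\qquad|z(A)|\le C2^{(d-2)j}[A]_j,\qquad\|V\|_h\le C4^m[V]_j .$$

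*(b) If $A$ is symmetric, then $\|A-z(A)n_e\|_h\le C2^{-dm}[A]_j$.*

*(c) $|\nu(V)|\le C4^{-j}[V]_j$, $\ |y(V)|\le C[V]_j$, and $\|\mathcal RV\|_h\le C2^{-m}[V]_j$.*

*Proof.* Pass from $[\cdot]_j$ to $\|\cdot\|_h$ in a monomial with $2n$ fields and $q$ derivatives. The product of the field weights is multiplied by

$$\big(2\cdot2^{-(d-2)m}\big)^n\,2^{-qm}.\tag{13}$$

The bracket is at most $1$. This gives the first and third bounds in (a). The second holds because only quadratic monomials without derivatives contribute to $z$.

To gain more we create derivatives. A *step* replaces $\nabla^\alpha\psi_x$ by $\nabla^\alpha\psi_{x'}$ plus a telescopic sum along a monotone path from $x'$ to $x$, and likewise for $\bar\psi$. Here $x'$ is the root or another point of the monomial. The sum has at most $dD(M)$ terms, each with one more derivative. No diameter increases, because the path stays in the smallest box containing the points of $M$ and the root. A step therefore multiplies the total weight on scale $j$ by at most $1+d2^{-j}D(M)$. A bounded number $n_0$ of steps is paid for by

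$$(1+d2^{-j}D)^{n_0}\,e^{2^{-h}D}\le Ce^{2^{-j}D}.$$

*Terms with at least four fields.* For $n\ge4$, the factor (13) is at most $C2^{-(d+1)m}$, since $4(d-2)\ge d+1$. For $n=2,3$, if no factor $\psi$ carries a derivative, use $\psi_{x'}\psi_x=\psi_{x'}(\psi_x-\psi_{x'})$ to create one. Do the same for $\bar\psi$. Then $q\ge2$, and $n(d-2)+2\ge d+1$. Hence the part $A_{\ge4}$ of degree at least four obeys

$$\|A_{\ge4}\|_h\le C2^{-(d+1)m}[A]_j .\tag{14}$$

*Quadratic terms.* Fix $q_0\in\{2,3\}$. In every monomial with fewer than $q_0$ derivatives, move the fields to the root by steps. This writes the quadratic part as $\Pi+A'$, where every monomial of $A'$ has at least $q_0$ derivatives and

$$\Pi=\sum_{|\alpha|+|\alpha'|<q_0}c_{\alpha\alpha'}\nabla^\alpha\bar\psi_0\nabla^{\alpha'}\psi_0 ,$$

$$|c_{\alpha\alpha'}|\le C2^{j(d-2+|\alpha|+|\alpha'|)}[A]_j,\qquad\|A'\|_h\le C2^{-(d-2+q_0)m}[A]_j .\tag{15}$$

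For (b), apply this with $q_0=2$ to $A-z(A)n_e$, whose norm $[\cdot]_j$ is at most $C[A]_j$. View its quadratic part as a bilinear form. It vanishes on the pair of functions $(1,1)$. By the reflections it also vanishes on $(1,x_i-\xi_i)$ and $(x_i-\xi_i,1)$, where $\xi$ is the midpoint of $e$. The form $A'$ vanishes on all these pairs, and the values of $\Pi$ on them determine its coefficients. Thus $\Pi=0$, and (b) follows from (14) and (15).

For (c), apply the same decomposition with $q_0=3$ to a density $v$ with $[v]_j\le2\cdot2^{-dj}[V]_j$. The translates of $A'$ have symbol $O(|p|^3)$. So $\nu(V)$ and $y(V)$ are Taylor coefficients of the symbol of $\sum_x\tau_x\Pi$, and (15) gives their bounds.

The symbol of $\sum_x\tau_x\Pi-\mathcal LV$ is a trigonometric polynomial of bounded degree, with coefficients $O([V]_j)$, and it is $O(|p|^3)$. Expand it in powers of the quantities $e^{\mathrm ip_i}-1$. This shows that it is the symbol of a combination of densities $\bar\psi_0\nabla^\alpha\psi_x$ with $|\alpha|=3$, $|x|\le C$ and coefficients $O([V]_j)$. Each has bulk norm at most $C2^{-h}$ on scale $h$. By (14) and (15), the remaining terms contribute at most $C2^{dm}2^{-(d+1)m}[V]_j$. $\square$

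### 2.5 Single scale integration and tree expansion

Let $\mathcal E_j^T$ be the truncated expectation associated with $\mathbb E_j$. For even elements $K_1,\dots,K_n$ it is given by the Brydges–Battle–Federbush formula, in the operator form of [20]:

$$\mathcal E^T_j(K_1,\dots,K_n)=\sum_T\int d\pi_T(\sigma)\;e^{\sum_{p,q}\sigma_{pq}\Delta^{pq}}\prod_{\{p,q\}\in T}(\Delta^{pq}+\Delta^{qp})\prod_{p=1}^nK_p(\psi^p)\Big|_{\psi^p=\psi}.\tag{16}$$

The sum is over trees on $\{1,\dots,n\}$. Each $\pi_T$ is a probability measure on positive semidefinite matrices with unit diagonal. The operator $\Delta^{pq}$ is $\Delta_{\bar\Gamma_j}$ with one derivative acting on $\bar\psi^p$ and the other on $\psi^q$.

We lift (16) to $\mathbb Z^d$ as follows. The first argument is a local functional rooted at $0$. Every other argument is a bulk functional or a periodized local functional $A^{\rm per}=\sum_{x\in L\mathbb Z^d}\tau_xA$. We keep $\bar\Gamma_j$ in the exponential, and use $\Gamma_j$ on the lines of $T$.

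Folding the result gives back the formula on the torus. Indeed, translating a whole branch of $T$ by a vector of $L\mathbb Z^d$ changes neither the exponential nor the folded fields. The sum over these translations periodizes the line attaching that branch.

If all arguments are bulk functionals, we use a density as first argument, and the result is a density. The lifted formula depends only on the functionals, not on their representations. It commutes with the lattice symmetries. For $n\ge2$ put

$$\mathcal T_j(K_1,\dots,K_n)=\mathbb E_{\ge j+1}\,\mathcal E^T_j\big(\mathbb E_{\ge j}^{-1}K_1,\dots,\mathbb E_{\ge j}^{-1}K_n\big).$$

**Lemma 4 (tree bound).** *With $\|A^{\rm per}\|_j:=\|A\|_j$,*

$$[\mathcal T_j(K_1,\dots,K_n)]_j\le C^nn!\prod_p\|K_p\|_j .\tag{17}$$

*If $K_2$ is the periodization of a functional rooted at $b$, then*

$$\|\mathcal T_j\|_{j+1}+|\mathcal T_j^\varnothing|\le e^{-|b|/2^{j+1}}C^nn!\prod_p\|K_p\|_j .\tag{18}$$

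*Proof.* Constant terms do not contribute, since every argument meets a line of $T$. By (11) and $\sqrt2\rho\ge\rho+4\gamma$, it suffices to bound $\mathbb E_{\ge j+1}\mathcal E_j^T$ by the product of the norms $\|\cdot\|_{j,\rho+3\gamma}$ of its arguments.

Expand the arguments in monomials. Fix $T$, with degrees $d_p$, and fix the fields on which its lines act. Let $D$ be the sum of the diameters of the monomials, roots included, and of the lengths of the lines. It bounds the diameter of the set of all points and roots involved.

A field not used by $T$ is contracted by the exponential, is contracted by $\mathbb E_{\ge j+1}$, or remains external. Gram's inequality applies to the exponential because $\sigma_{pq}$ is a Gram matrix of unit vectors. Hence each such field costs at most $(\rho+2\gamma)s_j(a)$.

Sum over the positions of the arguments, starting from the leaves. By (8), a line joining fields $a,a'$, together with its factor in $e^{2^{-j}D}$, costs at most:

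- $C2^{dj}s_j(a)s_j(a')$ when its far end is summed over $\mathbb Z^d$;
- $Cs_j(a)s_j(a')$ when it is summed over $L\mathbb Z^d$, because $L\ge2^j$.

The factor $2^{dj}$ is the one in the definition of the bulk norm.

In a monomial with $m$ fields there are $d_p!\binom m{d_p}$ ways to attach the lines. Since $\gamma\geq1$,

$$\binom m{d_p}(\rho+2\gamma)^{m-d_p}\le(\rho+3\gamma)^m .$$

Finally, Cayley's formula gives $\sum_T\prod_pd_p!\le8^n(n-2)!$. This proves (17).

In the situation of (18), the roots include $0$ and a point of $b+L\mathbb Z^d$. Thus $D\ge|b|$ and $e^{2^{-j-1}D}\le e^{-|b|/2^{j+1}}e^{2^{-j}D}$. By (13), the field weights do not increase from $[\cdot]_j$ to $\|\cdot\|_{j+1}$. $\square$

Write

$$F_j=V_j+J_eA_j+J_fA_j^*+J_eJ_fB_j .$$

Here $V_j$ is a bulk functional, $A_j$ and $B_j$ are rooted at $0$, and $A^*_j$ is the image of $A_j$ under the coordinate permutation and translation taking $e$ to $f$. The cumulant expansion of $\log\mathbb E_je^{\mathcal V_j}$ gives, for $0\le j\le N$,

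$$\begin{aligned}
V_{j+1}&=V_j+\mathcal N_j(V_j),&\mathcal N_j(V)&=\sum_{n\ge2}\tfrac1{n!}\mathcal T_j(V^{n}),\\
A_{j+1}&=A_j+\mathcal M_j(V_j)A_j,&\mathcal M_j(V)A&=\sum_{n\ge1}\tfrac1{n!}\mathcal T_j(A,V^n),\\
B_{j+1}&=B_j+\mathcal M_j(V_j)B_j+\mathcal P_j,\quad&\mathcal P_j&=\sum_{n\ge0}\tfrac1{n!}\mathcal T_j(A_j,A_j^{*\rm per},V_j^n).
\end{aligned}\tag{19}$$

The notation $V^n$ means that the argument is repeated $n$ times. Initially $B_0=0$, and $A_0=(1+y)\mathbb E_{\ge0}O_e$. Every $A_j$ is symmetric.

If $\|V\|_j,\|\tilde V\|_j\le\eta$ with $\eta$ small, Lemma 4 and multilinearity show that the series converge and that

$$\begin{aligned}
[\mathcal N_j(V)-\mathcal N_j(\tilde V)]_j&\le C\eta\,\|V-\tilde V\|_j,\\
[\mathcal M_j(V)A-\mathcal M_j(\tilde V)\tilde A]_j&\le C\|V-\tilde V\|_j\|\tilde A\|_j+C\eta\,\|A-\tilde A\|_j .
\end{aligned}\tag{20}$$

After folding, the sums in (19) satisfy $e^{\mathcal V_{j+1}}=\mathbb E_je^{\mathcal V_j}$ exactly. To see this, multiply $\mathcal V_j$ by a scalar in the closed unit disc. Both sides are analytic in that scalar and have the same Taylor series.

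## 3. Bounds on the renormalized expansion

### 3.1 The flow of the running coupling constants

**Proposition 5.** *For sufficiently small $\delta>0$ there is $\lambda_0>0$, independent of $L$, with the following properties. There are analytic functions $\nu_c(\lambda),y(\lambda)=O(\lambda)$ on $|\lambda|\le\lambda_0$ such that, for $y=y(\lambda)$ and $\nu=\nu_c(\lambda)+t$ with $|t|\le\delta4^{-N}$, the flow $V_j(t)$ is defined and analytic in $t$. For $j\le N$,*

$$\|V_j(0)\|_j\le C|\lambda|2^{-j},\qquad\|V_j(t)-V_j(0)\|_j\le C|t|4^j .\tag{21}$$

*Put $\mu(t)=\nu(V_{N+1}(t))$ and $u(t)=V_{N+1}^\varnothing(t)$. Then $\mu(0)=0$, and for $|t|\le\frac12\delta4^{-N}$,*

$$|\mu'(t)-1|\le\tfrac12,\qquad|u'(t)|\le C .\tag{22}$$

*Proof.* One contraction in $n_un_v$ produces $G_\Lambda(0)(n_u+n_v)-G_\Lambda(\mathbf e_1)(\bar\psi_u\psi_v+\bar\psi_v\psi_u)$. Hence, up to a constant,

$$V_0=(\nu+\lambda c')\mathsf n+(y+\lambda c'')\mathsf k-\lambda\mathsf q,\tag{23}$$

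where $c',c''$ are bounded uniformly in $L$. We impose $\mathcal LV_{N+1}=0$. Modulo constants, the flow with this condition is equivalent to

$$V_j=-\lambda\mathsf q+\sum_{i<j}\mathcal R\mathcal N_i(V_i)-\sum_{i=j}^N\mathcal L\mathcal N_i(V_i),\qquad0\le j\le N .\tag{24}$$

Use the norm $\max_j2^j\|V_j\|_j$ on sequences, and consider the ball of small radius $\eta$. By (12), (20) and Lemma 3(c), the $j$-th component of the right side of (24) is bounded by

$$C|\lambda|2^{-j}+C\eta^2\sum_{i<j}2^{-(j-i)}4^{-i}+C\eta^2\sum_{i\ge j}4^{-i}\le C(|\lambda|+\eta^2)2^{-j}.$$

The same computation gives the Lipschitz constant $C\eta$. There is thus a unique fixed point. It is analytic in $\lambda$ and obeys the first bound in (21). Its component $j=0$ determines $\nu_c$ and $y$ through (23).

Now add $t$ to $\nu$, keeping $y$ fixed. This adds $t\mathsf n$ and the constant $tG_\Lambda(0)$ to $V_0$. Put $x_j=4^{-j}\|V_j(t)-V_j(0)\|_j$. By (20) and Lemma 3(a),

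$$x_j\le C|t|+C\sum_{i<j}\big(|\lambda|2^{-i}+4^ix_i\big)x_i .$$

For small $\delta$ and $\lambda_0$, induction gives $x_j\le2C|t|$. This is the second bound in (21).

Consequently $\|V_j(t)\|_j\le\eta_j$ on the whole disc, where

$$\eta_j:=C(\lambda_02^{-j}+\delta4^{j-N}),\qquad\sum_{j\le N}\eta_j\le C(\lambda_0+\delta).\tag{25}$$

By (20) and Lemma 3(c),

$$|\mu(t)-t|\le C|t|\sum_j\eta_j,\qquad|u(t)-u(0)|\le C|t|+C|t|\sum_j2^{-dj}4^j\eta_j .$$

Cauchy's estimate gives (22). $\square$

From now on $\delta$, and then $\lambda_0$, are fixed small enough. We shall repeatedly use the following consequence of (25). If $x_j\le m_j+C\sum_{i<j}\eta_ix_i$ with $m_j$ nondecreasing, then $x_j\le2m_j$.

### 3.2 Integration of the zero mode

Evaluate the folded potential $\mathcal V_{N+1}=F_{N+1}$ on a constant field. The result is $U+W\bar\theta\theta$, where

$$\begin{aligned}
U&=|\Lambda|u+J_eU_e+J_fU_f+J_eJ_fU_{ef},\\
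W&=|\Lambda|\mu+J_ez_e+J_fz_f+J_eJ_fz_{ef}.
\end{aligned}$$

Here $U_e=U_f=A_{N+1}^\varnothing$ and $z_e=z_f=z(A_{N+1})$. Likewise $U_{ef}=B_{N+1}^\varnothing$ and $z_{ef}=z(B_{N+1})$. All these are analytic functions of $t$, and a prime denotes $\partial_t=\partial_\nu$.

Split the field into its constant part $\theta$ and its part of mean zero. The latter is Gaussian with covariance $G_\Lambda$, and $\Psi=|\Lambda|\theta$. Therefore, with a constant $\tau\neq0$ depending only on $\Lambda$,

$$Z=\tau\,e^UW,\qquad\int\bar\Psi\Psi e^S=\tau\,e^U|\Lambda|^2 .\tag{26}$$

The Ward identity (5) becomes

$$(\nu-\kappa)|\Lambda|^2=W\big(|\Lambda|-\kappa U'\big)-\kappa W' .\tag{27}$$

We draw two consequences. First take $J=0$ and $t=0$, so that $W=0$. We find that the physical value $\nu=\kappa$ corresponds to

$$t_*=\kappa-\nu_c=\frac{\kappa\,\mu'(0)}{|\Lambda|},\qquad|t_*|\le\tfrac14\delta4^{-N}.\tag{28}$$

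It thus lies inside the region that we control. Second, the coefficient of $J_e$ in (27) reads

$$(1-\kappa u')\,z_e=\kappa\,\mu\,U_e'+\frac{\kappa\,z_e'}{|\Lambda|}.\tag{29}$$

By (22) we may assume $|\kappa u'|\le1/2$ on the half disc $|t|\le\frac12\delta4^{-N}$.

### 3.3 The flow of the edge observable

Lemma 3(a) alone would give $\|A_j\|_j\le C2^{-(d-2)j}$. The next proposition gains two more powers.

**Proposition 6.** *For $|t|\le\frac12\delta4^{-N}$ and $j\le N$,*

$$\|A_j\|_j\le C2^{-dj}.\tag{30}$$

*For $|t|\le\frac14\delta4^{-N}$ we also have $|U_e'|+|z_e'|\le C$.*

*Proof.* Put $a_j=\|A_j\|_j$ and $M_j=\mathcal M_j(V_j)A_j$. Then $[M_j]_j\le C\eta_ja_j$. The functional $A_0$ does not depend on $t$, and both its norms on scale $0$ are bounded.

*Step 1: the extra subtraction.* Since $z_e=z(A_0)+\sum_{i\le N}z(M_i)$, we can write

$$A_j=\big(A_0-z(A_0)n_e\big)+\sum_{i<j}\big(M_i-z(M_i)n_e\big)+\Big(z_e-\sum_{i=j}^Nz(M_i)\Big)n_e .$$

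Lemma 3(a), (b) and (12) give

$$a_j\le C2^{-dj}+C\sum_{i<j}2^{-d(j-i)}\eta_ia_i+C2^{-(d-2)j}\Big(|z_e|+\sum_{i=j}^N2^{(d-2)i}\eta_ia_i\Big).$$

Let $\phi_j=2^{-dj}+|z_e|2^{-(d-2)j}$. The sequence $2^{dj}\phi_j$ is nondecreasing, and $2^{(d-2)j}\phi_j$ is nonincreasing. Hence the finite number $\Theta=\max_{j\le N}a_j/\phi_j$ satisfies $\Theta\le C+C\Theta\sum_i\eta_i$. By (25), for all $|t|\le\delta4^{-N}$,

$$a_j(t)\le C\big(2^{-dj}+|z_e(t)|\,2^{-(d-2)j}\big).\tag{31}$$

It remains to prove that $z_e=O(4^{-N})$.

*Step 2: dependence on $t$.* Put $\zeta=|z_e(0)|$ and

$$m_i=2^{(d-2)i}[M_i(t)-M_i(0)]_i,\qquad S_j=\sum_{i<j}m_i .$$

Lemma 3(a) gives $2^{(d-2)j}\|A_j(t)-A_j(0)\|_j\le CS_j$. By (20), (21), and (31) at $t=0$,

$$m_i\le C|t|(1+\zeta4^i)+C\eta_iS_i .$$

Therefore $S_j\le C|t|(j+\zeta4^j)$ for $j\le N+1$. It follows that

$$|z_e(t)-z_e(0)|\le C|t|\,(N+1+\zeta4^N),\qquad|U_e(t)-U_e(0)|\le\sum_{i\le N}2^{-(d-2)i}S_{i+1}.\tag{32}$$

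*Step 3: the Ward identity at $t=0$.* Since $\mu(0)=0$, (29) and (32) give

$$\zeta\le C|\kappa|\,\frac{N+1+\zeta4^N}{|\Lambda|}.$$

Now $|\Lambda|\ge8^N$ and $\kappa$ is small, so $\zeta\le C4^{-N}$. Inserting this in (32) and using Cauchy's estimate, we obtain $|z_e'|\le C(N+1)$ and $|U_e'|\le C$ on the half disc.

*Step 4: the Ward identity on the half disc.* There $|\mu(t)|\le2|t|$, so (29) yields

$$|z_e(t)|\le C|t|+\frac{C(N+1)}{|\Lambda|}\le C4^{-N}.$$

With (31) this proves (30). One more Cauchy estimate gives $|z_e'|\le C$ on the quarter disc. $\square$

### 3.4 Two edges, and the proof of Theorem 2

Let $|t|\le\frac12\delta4^{-N}$. By (18) and (30),

$$\|\mathcal P_j\|_{j+1}+|\mathcal P_j^\varnothing|\le C\pi_j,\qquad\pi_j:=2^{-2dj}e^{-|b|/2^{j+1}}.$$

For $h\ge j+1$, rescaling the field weights gives $\|\mathcal P_j\|_h\le C2^{-(d-2)(h-j)}\pi_j$. Also $|z(\mathcal P_j)|\le C2^{(d-2)j}\pi_j$. Using (19), (20) and Lemma 3(a), we obtain

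$$2^{(d-2)j}\|B_j\|_j\le C\sum_{i<j}2^{(d-2)i}\big(\pi_i+\eta_i\|B_i\|_i\big),$$

and hence $2^{(d-2)j}\|B_j\|_j\le C\sum_{i<j}2^{(d-2)i}\pi_i$. Summing the constant terms and the values of $z$ over the scales gives

$$|U_{ef}|\le C\sum_j\pi_j\le C\ell^{-2d},\qquad|z_{ef}|\le C\sum_j2^{(d-2)j}\pi_j\le C\ell^{-d-2}.\tag{33}$$

On the quarter disc, Cauchy's estimate bounds $U_{ef}'$ and $z_{ef}'$ by $CL^2$ times the same quantities.

Since $y(\lambda)=O(\lambda)$ uniformly in $L$, Rouché's theorem shows that $\lambda\mapsto\lambda/(1+y(\lambda))^2$ covers a disc $|\varepsilon|\le\varepsilon_0$ independent of $L$. Given $\varepsilon\ne0$ in this disc, choose the corresponding $\lambda$ and put $t=t_*$. The left side of (27) vanishes, so (26) gives

$$Z=\tau\,e^U\,\frac{\kappa W'}{|\Lambda|-\kappa U'} .$$

At $J=0$ this is nonzero by (22). Thus $\mathcal Z(\varepsilon,1)\ne0$ by (7). The same is true at $\varepsilon=0$, where $\mathcal Z$ counts spanning trees.

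Taking the coefficient of $J_eJ_f$ in $\log Z$, we get

$$\operatorname{Cov}(e,f)=U_{ef}+\frac{z_{ef}'}{|\Lambda|\mu'}-\frac{z_e'z_f'}{(|\Lambda|\mu')^2}+\frac{\kappa U_{ef}'}{|\Lambda|(1-\kappa u')}+\frac{\kappa^2U_e'U_f'}{|\Lambda|^2(1-\kappa u')^2}.$$

By (33) and Proposition 6, the five terms are bounded by constants times

$$\ell^{-2d},\qquad L^{2-d}\ell^{-d-2},\qquad L^{-2d},\qquad L^{2-d}\ell^{-2d},\qquad L^{-2d}.$$

Since $\ell\le L$, this proves (3) for $\varepsilon\neq0$. The case $\varepsilon=0$ follows by continuity. $\square$

## 4. Evaluation of the edge correlation

By Theorem 2 and Cauchy's estimate, for $|\varepsilon|\le\varepsilon_0/2$,

$$\operatorname{Cov}(e,f)=\mathcal C_0+\varepsilon\,\mathcal C_1+O(\varepsilon^2\ell^{-2d}),\qquad|\mathcal C_1|\le C\ell^{-2d},\tag{34}$$

uniformly in $L,e,f$. We now compute $\mathcal C_0$ and $\mathcal C_1$.

### 4.1 The two lowest orders

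Define

$$Q=\sum_g(\nabla_g\varphi)^2(\nabla_g\chi)^2,\qquad P=\sum_g(\nabla_g\varphi)^2(\bar\chi_g-\bar\chi_e)^2 .$$

**Lemma 7.** *$\mathcal C_0=-Y^2$ and $\mathcal C_1=-3P-\frac14Q+O(|Y|\ell^{-d})$.*

*Proof.* Choose a vertex $r$ at distance at least $\lfloor L/4\rfloor$ from $0$ and from $b$. Let $\mathcal G$ be the Green function with conductances $w$, grounded at $r$. Differentiate (4) in $\nu_r$ at $\nu_x\equiv\kappa=\varepsilon$. This expresses $\mathcal Z$ as the integral with $n_r$ inserted, which sets the field at $r$ to zero. Wick's rule gives

$$\mathcal Z(\varepsilon,w)=(\det\mathcal G)^{-1}\big(1+\varepsilon\Phi+O(\varepsilon^2)\big),$$

$$\Phi=\sum_v\mathcal G_{vv}-\sum_{g=\{u,v\}}w_g\big(\mathcal G_{uu}\mathcal G_{vv}-\mathcal G_{uv}^2\big),$$

where the determinant is taken on $\Lambda\setminus\{r\}$.

For $g=\{u,v\}$ put $p=\mathcal G_{uu}-\mathcal G_{uv}$ and $q=\mathcal G_{vv}-\mathcal G_{uv}$. The equation for $\mathcal G$ implies $\sum_v\mathcal G_{vv}=\sum_gw_g(\mathcal G_{uu}p+\mathcal G_{vv}q)$. Hence

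$$\Phi=\sum_gw_g(p^2-pq+q^2)=\frac14\sum_gw_gR_g^2+\frac34\sum_gw_g(\nabla_g\mathsf D)^2 ,\tag{35}$$

where $R_g=p+q$ is the effective resistance across $g$ and $\mathsf D(v)=\mathcal G_{vv}$.

Normalize the potentials by $\varphi=\mathcal Gb_e$ and $\chi=\mathcal Gb_f$. Then

$$\partial_{w_e}\mathcal G=-\varphi\varphi^{\mathsf T},\qquad\partial_{w_f}\mathcal G=-\chi\chi^{\mathsf T},\qquad\partial_{w_e}\partial_{w_f}\mathcal G=Y(\varphi\chi^{\mathsf T}+\chi\varphi^{\mathsf T}).$$

Since $-\partial_{w_e}\log\det\mathcal G=R_e$, we get $\mathcal C_0=\partial_{w_f}R_e=-Y^2$. Moreover $\mathcal C_1=\partial_{w_e}\partial_{w_f}\Phi$.

At $w\equiv1$ all the $R_g$ have a common value $R\le1$. Write $\mathcal D(u,v)=\sum_g\nabla_gu\nabla_gv$. For every function $u$ we have $\mathcal D(\varphi,u)=\nabla_eu$ and $\mathcal D(\chi,u)=\nabla_fu$. The mixed derivative of the first term in (35) is therefore

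$$\tfrac12Q+RY\,\mathcal D(\varphi,\chi)-RY^2=\tfrac12Q .$$

That of the second term is

$$\tfrac32\Big(\mathcal D(\varphi^2,\chi^2)+2Y\,\mathcal D(\mathsf D,\varphi\chi)-2Y\bar\chi_e\nabla_e\mathsf D-2Y\bar\varphi_f\nabla_f\mathsf D\Big).\tag{36}$$

By (10) and the choice of $r$,

$$|\varphi(x)|\le C(1+|x|)^{1-d},\qquad|\chi(x)|\le C(1+|x-b|)^{1-d},\qquad|Y|\le C\ell^{-d}.$$

Also $\mathsf D(v)=2G_\Lambda(0)-2G_\Lambda(v-r)$. Thus $\nabla_e\mathsf D$ and $\nabla_f\mathsf D$ are $O(L^{1-d})$, and

$$\mathcal D(\mathsf D,\varphi\chi)=\frac2{|\Lambda|}\sum_x\varphi(x)\chi(x)=O(L^{-d}).$$

The last three terms in (36) are then $O(|Y|\ell^{-d})$.

For the first we use the product rule $\nabla_g(uv)=\bar u_g\nabla_gv+\bar v_g\nabla_gu$. It gives $\mathcal D(\varphi^2,\chi^2)=4X$, where

$$X=\sum_g\bar\varphi_g\bar\chi_g\nabla_g\varphi\,\nabla_g\chi .$$

Put $\tilde\chi=\chi-\bar\chi_e$, and expand both sides of $\mathcal D(\varphi,\varphi\tilde\chi^2)=\nabla_e(\varphi\tilde\chi^2)$. The average of $\tilde\chi^2$ on $g$ is $(\bar\chi_g-\bar\chi_e)^2+\frac14(\nabla_g\chi)^2$. Also $\mathcal D(\varphi^2,\chi)=2\bar\varphi_fY$. We find

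$$P+\tfrac14Q+2X-2\bar\chi_e\bar\varphi_fY=\tfrac14RY^2 .$$

Since $|\bar\chi_e\bar\varphi_f|\le C\ell^{2-2d}\le C\ell^{-d}$, this gives $6X=-3P-\frac34Q+O(|Y|\ell^{-d})$. Finally $\mathcal C_1=\frac12Q+6X+O(|Y|\ell^{-d})$. $\square$

### 4.2 Non-degeneracy of the first correction

**Lemma 8.** *There is $c>0$ such that $Q\ge c\,\ell^{-2d}$ whenever $\ell\le cL$.*

*Proof.* We first work on $\mathbb Z^d$. There $G(x)=\int_0^\infty\prod_iq_t(x_i)\,dt$, where $q_t$ is the one-dimensional heat kernel. It is positive, even, and strictly decreasing in $|x_i|$.

Let $g$ be an edge not parallel to $e$. Then $\nabla_g\varphi$ is the integral of two first differences of $q_t$, in different coordinates, times positive factors. Each difference has a strict sign independent of $t$. Hence $\nabla_g\varphi\ne0$. In the same way $\nabla_g\chi\ne0$ for every edge $g$ not parallel to $f$. Also $\nabla_e\varphi=1/d$.

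By (10), the corresponding gradients on the torus differ from these by $O(L^{-d})$. Let $g_m=\{0,\mathbf e_m\}$. For large $L$ we conclude that $|\nabla_{g_m}\varphi|\ge c$ for all $m$, so

$$Q\ge c\sum_{m=1}^d(\nabla_{g_m}\chi)^2 .\tag{37}$$

We use the expansion [23]

$$G(x)=a_d|x|_2^{2-d}+G_1(x)+O(|x|^{-d-1}),$$

where $a_d>0$ and $G_1$ is smooth and homogeneous of degree $-d$. Together with (10), it gives for $b\neq0$

$$\nabla_{g_m}\chi=-a_d\,\partial_m\partial_k|x|_2^{2-d}\big|_{x=b}+O(\ell^{-d-1})+O(L^{-d}).$$

The Hessian of $|x|_2^{2-d}$ has eigenvalues $(d-1)(d-2)|x|_2^{-d}$ and $-(d-2)|x|_2^{-d}$. Its $k$-th column therefore has norm at least $c\ell^{-d}$. By (37), this proves the lemma for $\ell_0\le\ell\le cL$, with $\ell_0$ large and $c$ small.

There are finitely many pairs with $\ell<\ell_0$. For each, choose $m\ne k$. Then $\nabla_{g_m}\chi\ne0$ on $\mathbb Z^d$, and (37) bounds $Q$ below uniformly for large $L$. Since $\ell\ge1$, decreasing $c$ in the condition $\ell\le cL$ ensures that $L$ is large. $\square$

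### 4.3 Proof of Theorem 1

Take $\varepsilon=1/\beta$. The upper bound in (2) follows from (34) and $\mathcal C_0=-Y^2$.

For the lower bound, combine (34) with Lemma 7 and with

$$C\varepsilon|Y|\ell^{-d}\le\tfrac12Y^2+\tfrac12C^2\varepsilon^2\ell^{-2d}.$$

For every pair of distinct edges of $\Lambda$ this gives

$$-\operatorname{Cov}(e,f)\ge\tfrac12Y^2+\varepsilon\big(3P+\tfrac14Q\big)-C\varepsilon^2\ell^{-2d}.$$

If $\ell\le cL$, Lemma 8 shows that the last term is absorbed by $\varepsilon Q/8$ once $\varepsilon$ is below a constant depending only on $d$. This proves (2). If $\ell>cL$, we drop the nonnegative terms and obtain $\operatorname{Cov}(e,f)\le C\beta^{-2}L^{-2d}$.

Any fixed pair of edges of $\mathbb Z^d$ satisfies $\ell\le cL$ for large $L$. Its transfer current on $\Lambda$ converges to that of $\mathbb Z^d$ by (10). Passing to the limit in (2) proves (ii). $\square$

## Appendix A. Proof of Lemma 2

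Let $\hat H(p)=\sum_i(2-2\cos p_i)$, and let $\mathsf p_t$ be the kernel of $e^{-tH}$ on $\mathbb Z^d$. In its Fourier integral, shift the momentum conjugate to the largest coordinate of $x$ by $\pm\mathrm i\eta$, with $\eta=8/\sqrt{1+t}$. The real part of the shifted symbol is at least $\hat H(p)-2(\cosh\eta-1)$, and $t(\cosh\eta-1)\le C$. Each difference contributes a factor at most $C(|p|+\eta)$. Hence

$$|\nabla^\alpha\mathsf p_t(x)|\le C(1+t)^{-(d+|\alpha|)/2}e^{-8|x|/\sqrt{1+t}},\qquad|\alpha|\le6 .\tag{38}$$

Put $t_0=0$ and $t_j=4^j$ for $j\ge1$. For $j<N$ define

$$\Gamma_j=\int_{t_j}^{t_{j+1}}\mathsf p_t\,dt .$$

Then (8) follows from (38). Moreover $0\le\hat\Gamma_j(p)\le4^{j+1}e^{-t_j\hat H(p)}$.

The remainder $\bar\Gamma_N=G_\Lambda-\sum_{j<N}\bar\Gamma_j$ has Fourier coefficients $e^{-4^N\hat H(p)}/\hat H(p)$ for $p\ne0$, and $-4^N$ for $p=0$. Using $\hat H(p)\ge c|p|^2$ and $2^j\le L<2^{N+1}$, we get for all $j\le N$ and $0\le m\le6$

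$$\frac1{|\Lambda|}\sum_p|\hat\Gamma_j(p)|\,|p|^m\le C2^{-j(d-2+m)} .$$

Summing over the scales proves (9), because $d\geq3$. The case $j=N$ also gives $|\nabla^\alpha\bar\Gamma_N|\le CL^{2-d-|\alpha|}$.

Choose a smooth compactly supported function $\vartheta$ on $\mathbb R^d$, invariant under the cubic group, with $\sum_{n\in\mathbb Z^d}\vartheta(\cdot+n)=1$. Set $\Gamma_N(x)=\vartheta(x/L)\bar\Gamma_N(x)$. Its periodization is $\bar\Gamma_N$, and it satisfies (8) by the discrete Leibniz rule.

Summing (8) over scales and periodic images gives the first bound in (10). For the second, write

$$G_\Lambda-G=\sum_{j<N}(\bar\Gamma_j-\Gamma_j)+\bar\Gamma_N-\int_{4^N}^\infty\mathsf p_t\,dt .$$

For $|x|\le L/2$, the derivatives $\nabla^\alpha$ of the first sum are bounded by $C\sum_j2^{-j(d-2+|\alpha|)}e^{-L/2^j}\le CL^{2-d-|\alpha|}$. The other two terms obey the same bound, by the estimate on $\bar\Gamma_N$ and by (38). $\square$
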